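# The σ₂-Yamabe problem on orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a compact Riemannian orbifold, the σ₂-Yamabe problem asks for a conformal metric whose Schouten tensor has constant second elementary symmetric function. For admissible metrics on manifolds the problem is always solvable. The general proof rests on the classical Yamabe problem and the positive mass theorem, and both of these fail on orbifolds. In this paper we settle the problem for admissible orbifolds of dimension $n\ge4$, with arbitrary singular set. A solution exists if and only if the orbifold is not the conformal compactification of a non-flat, Ricci-flat ALE space. When a solution exists, it can be chosen invariant under any compact group of symmetries.

## 1. Introduction

Let $(M,g_0)$ be a compact Riemannian manifold or orbifold of dimension $n$. For a metric $g$ with Ricci tensor $Ric_g$ and scalar curvature $R_g$, let
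$$A_g=\frac1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big)$$
be the Schouten tensor, and let $\sigma_k(g)$ be the $k$-th elementary symmetric function of its eigenvalues. The σ₂-Yamabe problem, introduced by Viaclovsky [V1], is to find $g$ in the conformal class $[g_0]$ with
$$\sigma_2(g)=\text{constant}.\tag{1.1}$$
The equation is elliptic at *admissible* metrics, namely those with $\sigma_1(g)>0$ and $\sigma_2(g)>0$. One assumes that $[g_0]$ contains such a metric.

On manifolds, (1.1) was solved by Chang, Gursky and Yang [CGY] for $n=4$, and by Gursky and Viaclovsky [GV] for $n=3$. The locally conformally flat case is due to Guan and Wang [GuW] and to Li and Li (see [LL]), and the other metrics with $n>8$ were treated by Ge and Wang [GeW]. Sheng, Trudinger and Wang [STW] covered all $n\ge4$. They derived the strict inequality needed for compactness from the corresponding inequality of Aubin [Au] and Schoen [S] for the scalar curvature.

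On orbifolds that inequality is not available. Akutagawa and Botvinnik [AB, Ak] identified the threshold below which the orbifold Yamabe problem is solvable. But asymptotically locally Euclidean (ALE) spaces can have negative mass [Le], and Viaclovsky showed that the Yamabe problem has no solution on compactified hyperkähler ALE spaces [V2], nor on certain weighted projective spaces [V3]. See [JV] for further results. For equation (1.1) on singular spaces, the closest work known to us is that of Fang and Wei [FW] on conic 4-spheres.

In this paper we determine exactly which admissible orbifolds of dimension $n\ge4$ carry a solution of (1.1). For $z\in M$, let $\mathcal G_z$ be the Green function of the conformal Laplacian with pole $z$. The *Green metric*
$$\hat g_z=\mathcal G_z^{4/(n-2)}g_0\tag{1.2}$$
is a complete, scalar-flat ALE metric on $M\setminus\{z\}$. We prove that (1.1) is solvable if and only if no Green metric is Ricci-flat without being flat.

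The sign of the mass plays no role. The reason lies in the identity
$$\sigma_2(g)=\frac{R_g^2}{8n(n-1)}-\frac12|\mathring A_g|^2,\tag{1.3}$$
where $\mathring A_g$ is the trace-free part of $A_g$. For a bubble of size $\varepsilon$ at $z$, the mass enters the integral of the first term at order $\varepsilon^{n-2}$. The Ricci curvature of $\hat g_z$ enters the integral of the second term at order $\varepsilon^{n-4}$, and always with a favourable sign.

The argument works in the presence of a compact symmetry group. It therefore also solves the σ₂ version of the equivariant Yamabe problem of Hebey and Vaugon [HV]. For manifolds without symmetry, it gives a solution of (1.1) which does not use the positive mass theorem.

The results are stated in Section 2, together with an outline of the proof. Section 3 contains the a priori estimates and a Picone type inequality. In Section 4 we prove existence below a critical level, and in Section 5 we show that the infimum lies below this level. Section 6 treats Ricci-flat Green metrics and completes the proof. Examples are given in Section 7.

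## 2. The main results

**2.1. Statement of the results.** Throughout, $(M,g_0)$ is a compact connected Riemannian orbifold of dimension $n\ge4$. Each $x\in M$ has a neighbourhood which is the quotient of a ball by a finite group $\Gamma_x\subset O(n)$. Functions and metrics are called smooth if their lifts to these charts are smooth. The singularities need not be isolated. We assume that

- **(H1)** the metric $g_0$ is admissible;
- **(H2)** $G$ is a compact group of isometries of $g_0$, possibly trivial.

The word *invariant* refers to $G$.

**Theorem 2.1.** *Under (H1) and (H2) the following are equivalent.*

(a) *The class $[g_0]$ contains a smooth metric with constant $\sigma_2$.*

(b) *The class $[g_0]$ contains a smooth, admissible, invariant metric with constant $\sigma_2$.*

(c) *There is no point $z\in M$ whose Green metric $\hat g_z$ is Ricci-flat but not flat.*

Condition (c) can fail for admissible orbifolds, see §7.1. It always holds on manifolds.

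**Corollary 2.1.** *Let $(M,g_0)$ be a closed admissible manifold, $n\ge4$. Then every compact group of conformal transformations preserves some metric in $[g_0]$ with constant $\sigma_2$.*

We write conformal metrics as $g_w=e^{2w}g_0$, and set
$$\mathcal F(w)=\int_M\sigma_2(g_w)\,dv_{g_w},\qquad \mathcal Y(w)=\frac{\mathcal F(w)}{\operatorname{Vol}(g_w)^{(n-4)/n}}.$$
Define
$$Y=\inf\{\mathcal Y(w)\ :\ w\text{ smooth and invariant},\ R_{g_w}>0\}.\tag{2.1}$$
The competitors in (2.1) are not required to be admissible. Let $\omega$ be the volume of the unit sphere $S^n$. The critical level is
$$Y^*=\frac{n(n-1)}8(\theta\omega)^{4/n},\qquad\text{where}\quad \theta=\inf_{x\in M}\frac{\#(Gx)}{|\Gamma_x|}\in(0,\infty].\tag{2.2}$$
Since $|\Gamma_x|$ takes finitely many values, $\theta$ is attained whenever it is finite. Theorem 2.1 rests on three lemmas.

**Lemma 2.1.** *If $Y<Y^*$, then $Y$ is attained by an admissible invariant solution of (1.1).*

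**Lemma 2.2.** *We have $Y<Y^*$, unless there is a point $z$, fixed by $G$, such that $\hat g_z$ is Ricci-flat.*

**Lemma 2.3.** *If (1.1) has a solution in $[g_0]$ and $\hat g_z$ is Ricci-flat for some $z$, then $\hat g_z$ is flat.*

**2.2. Outline of the proof.** Lemma 2.1 is proved by subcritical approximation and blow-up, as on manifolds [GeW, STW]. We obtain the subcritical solutions by iterating an auxiliary equation with prescribed right hand side. A Picone type inequality shows that the energy decreases along the iteration.

It is essential that the iteration may start from any metric of positive scalar curvature. On manifolds, Ge, Wang and Wei [GWW] proved that enlarging the class of competitors in this way does not change the infimum. Like them, we use a flow built from the quotient operator of [GLW].

For Lemma 2.2 we compare $\mathcal Y$ with the square of the Yamabe quotient, as in [Gu, STW]. The new point is that the Yamabe quotient may exceed its own threshold by $O(\varepsilon^{n-3})$. A linear eigenvalue problem turns such a test function into a metric of nonnegative scalar curvature. Away from the bubbles this metric is close to a multiple of a Green metric, and the last term of (1.3) gains $c\,\varepsilon^{n-4}$.

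The Ricci curvature of the Green metric plays a similar role for the Paneitz operator in the work of Hang and Yang [HY]. Their identity gives Lemma 2.2 for four-manifolds with trivial $G$. Lemma 2.3 is an argument of Obata type [O], as is the nonexistence result in [V2]. See [W] for a related argument for $\sigma_2$ on closed Einstein manifolds.

**2.3. Notation and standard facts.** Derivatives, norms and integrals refer to $g_0$ unless otherwise indicated. The Schouten tensor of $g_w$ is
$$A_w=A_0-\nabla^2w+dw\otimes dw-\tfrac12|\nabla w|^2g_0,\qquad A_0=A_{g_0}.\tag{2.3}$$
We compute $\sigma_k(A_w)$ with respect to $g_0$, so that $\mathcal F(w)=\int e^{(n-4)w}\sigma_2(A_w)$. We call $w$ admissible if $g_w$ is.

By the Bianchi identity, $\sigma_1(g)g-A_g$ is divergence free. Hence [V1]
$$\mathcal F'(w)\varphi=(n-4)\int e^{(n-4)w}\sigma_2(A_w)\,\varphi.\tag{2.4}$$
In particular $\mathcal F\equiv Y$ when $n=4$.

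Recall that $2\sigma_2(A)=\sigma_1(A)^2-|A|^2$. The admissible matrices form the convex cone $\{\sigma_1(A)>|A|\}$. On this cone $\partial\sigma_2/\partial A=\sigma_1(A)I-A$ is positive definite and $\sigma_2^{1/2}$ is concave.

The maximum principle and the interior estimates of Evans–Krylov and Schauder [GT, K] are applied in orbifold charts. The conformal Laplacian
$$L=-\tfrac{4(n-1)}{n-2}\Delta+R_{g_0}$$
is coercive by (H1). Its Green function, defined by $L\mathcal G_z=\delta_z$, is positive, and is smooth in both variables off the diagonal. If $r$ is the distance to $z$, then as $r\to0$
$$\mathcal G_z=c_z\,r^{2-n}(1+o(1)),\qquad|\nabla\mathcal G_z|\le Cr^{1-n}.\tag{2.5}$$

We shall use the following case of a theorem of Li and Li [LL, Theorem 1.3].

**Liouville theorem.** *Let $p\le4$, and let $w$ be a smooth admissible solution of $\sigma_2(A_w)=e^{pw}$ on Euclidean space $(\mathbb R^n,g_E)$. Then $p=4$, and $e^{2w}g_E$ is the pull-back of a round metric on $S^n$ by an inverse stereographic projection.*

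## 3. The a priori estimates

**3.1. Estimates for first and second derivatives.** For $\sigma_1(A)>0$ and $\psi>0$, set
$$Q(A,\psi)=\frac{\sigma_2(A)-\psi^2}{\sigma_1(A)}=\frac12\Big(\sigma_1-\frac{|A|^2+2\psi^2}{\sigma_1}\Big).$$
The second expression shows that $Q$ is concave in $(A,\psi)$. Its derivatives satisfy
$$Q^{ij}=\frac12\Big(1+\frac{|A|^2+2\psi^2}{\sigma_1^2}\Big)\delta_{ij}-\frac{A_{ij}}{\sigma_1}\ \ge\ \frac{\psi^2}{\sigma_1^2}\delta_{ij},\tag{3.1}$$
$$\mathcal T:=\sum_iQ^{ii}\ge\frac{n-1}2+\frac{n\psi^2}{\sigma_1^2}\ \ge\ \frac{2\psi}{\sigma_1}=-Q_\psi.\tag{3.2}$$
Given $h\in C^\infty(M)$ and a constant $\beta$ with $|\beta|\le4$, consider the parabolic equation
$$w_t=-Q(A_w,\psi),\qquad\psi^2=e^{h+\beta w},\qquad\sigma_1(A_w)>0.\tag{3.3}$$
Its stationary solutions are the admissible solutions of $\sigma_2(A_w)=e^{h+\beta w}$. Following [Ch], we estimate the function
$$H=-\Delta w+|\nabla w|^2.$$

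**Lemma 3.1.** *Let $w$ be a smooth solution of (3.3) on $M\times[0,T]$. Put $m=\sup\psi$ and $b=\sup(-\Delta h)\ge0$. Then*
$$H\le\max\Big\{\max_MH(\cdot,0),\ C\big(1+m+\sqrt{mb}\big)\Big\}.\tag{3.4}$$
*If $w$ is stationary, then*
$$|\nabla w|^2+|\nabla^2w|\le C\big(1+m+\sqrt{mb}\big).\tag{3.5}$$
*The constant $C$ depends only on $g_0$.*

*Proof.* By (2.3),
$$0<\sigma_1(A_w)=\sigma_1(A_0)+H-\tfrac n2|\nabla w|^2.\tag{3.6}$$
Hence $|\nabla w|^2+|H|\le C(1+|\nabla^2w|)$.

Let $D=\Delta-2\nabla w\cdot\nabla$. By (3.3) and concavity,
$$H_t=-Dw_t\le Q^{ij}D(A_w)_{ij}+Q_\psi D\psi.$$
Write $\equiv$ for equality up to terms bounded by $C(1+|\nabla^2w|)$. The Ricci identities give $Dw_i=-H_i+O(|\nabla w|)$. At a point where $\nabla H=0$ they also give
$$-Dw_{ij}\equiv H_{ij}-2w_{ki}w_{kj},\qquad D(w_iw_j)\equiv2w_{ki}w_{kj},\qquad\tfrac12D|\nabla w|^2\equiv|\nabla^2w|^2.$$
Therefore $D(A_w)_{ij}\equiv H_{ij}-|\nabla^2w|^2\delta_{ij}$ at such a point.

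With $\ell=\log\psi=\frac12(h+\beta w)$ we have
$$-\frac{D\psi}\psi=-\Delta\ell-|\nabla\ell|^2+2\nabla w\cdot\nabla\ell\le-\Delta\ell+|\nabla w|^2\le b+C(1+|\nabla^2w|).$$
Using (3.1) and (3.2), we obtain at any spatial maximum of $H$
$$H_t\le\mathcal T\big\{-|\nabla^2w|^2+C(1+m)(1+|\nabla^2w|)+mb\big\}.$$
If $H_t\ge0$ there, then $|\nabla^2w|$, and hence $H$, is at most $C(1+m+\sqrt{mb})$. This proves (3.4).

In the stationary case $H_t=0$, so the same bound holds for $\max H$. Then (3.5) follows from (3.6) and $|A_w|<\sigma_1(A_w)$. $\square$

**3.2. The parabolic equation.**

**Lemma 3.2.** *Let $\beta=-\gamma$ with $0<\gamma<1$. For every smooth initial function with $\sigma_1(A_w)>0$, the solution of (3.3) exists for all time. It converges smoothly to the unique admissible solution of*
$$\sigma_2(A_w)=e^{h-\gamma w}.\tag{3.7}$$

*Proof.* The equation is parabolic by (3.1), so a solution exists for a short time. The constants below do not depend on time.

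At a spatial maximum of $w$ we have $A_w\ge A_0$. Hence $w_t\le-Q(A_0,\psi)$ there, and this is negative when $w$ is large, by (H1). At a spatial minimum, $w_t\ge-Q(A_0,\psi)$, and this is positive when $-w$ is large. Therefore $|w|\le C$ and $C^{-1}\le\psi\le C$.

The function $w_t$ satisfies a linear parabolic equation whose zero order coefficient is $-\gamma\psi^2/\sigma_1<0$. Hence $|w_t|\le C$. By the definition of $Q$,
$$|A_w|^2+2\psi^2\le\sigma_1^2+C\sigma_1.\tag{3.8}$$
This bounds $\sigma_1$ from below. By (3.4) and (3.6), $\sigma_1$ and $|\nabla w|$ are bounded from above. Then (3.8) bounds $|\nabla^2w|$.

Thus the equation is uniformly parabolic. Krylov's estimates and the Schauder theory give bounds for all derivatives, and existence for all time. The zero order coefficient above is now at most $-c<0$. So $w_t$ decays exponentially, and $w$ converges to an admissible solution of (3.7). Uniqueness follows from the maximum principle. $\square$

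**3.3. The auxiliary equation.**

**Lemma 3.3.** *Let $h\in C^l(M)$, $l\ge2$. There is a unique pair $(\Lambda,w)$, where $\Lambda>0$ is a constant and $w$ is an admissible $C^2$ function of mean zero, such that*
$$\sigma_2(A_w)=\Lambda e^h.\tag{3.9}$$
*Moreover $\|w\|_{C^{l+1}}+|\log\Lambda|$ is bounded in terms of $\|h\|_{C^l}$. If $h$ is invariant, so is $w$.*

*Proof.* Suppose first that $h$ is smooth, and let $w_\gamma$ solve (3.7). Evaluating (3.7) at the extrema of $w_\gamma$ gives $|\gamma w_\gamma|\le\|h\|_{C^0}+C$. So the right hand side of (3.7) lies between positive constants independent of $\gamma$.

Let $c_\gamma$ be the mean of $w_\gamma$. By (3.5) and the Evans–Krylov and Schauder estimates, $w_\gamma-c_\gamma$ is bounded in $C^{l+1,\alpha}$ in terms of $\|h\|_{C^l}$. Along a sequence $\gamma\to0$ we obtain a solution of (3.9), with $\Lambda=\lim e^{-\gamma c_\gamma}$. For general $h$ we approximate.

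Suppose $(\Lambda_1,w_1)$ and $(\Lambda_2,w_2)$ are solutions with $\Lambda_1\ge\Lambda_2$. Then $w_1-w_2$ is a supersolution of a linear elliptic equation without zero order term. By the strong maximum principle it is constant. This proves uniqueness, and invariance follows. $\square$

**Lemma 3.4 (Picone type inequality).** *Let $n\ge5$, and let $\bar w$ and $w$ be smooth. If $\bar w$ is admissible and $R_{g_w}>0$, then*
$$\mathcal F(w)\ge\int e^{(n-4)w}\sigma_2(A_{\bar w}).\tag{3.10}$$

*Proof.* Let $0<\gamma<1$ and $a=n-4-\gamma>0$. Define $h$ by $e^h=\sigma_2(A_{\bar w})e^{\gamma\bar w}$, so that $\bar w$ is the solution of (3.7). Put
$$I(w)=\frac{\mathcal F(w)}{n-4}-\frac1a\int e^{h+aw}.$$
Along the flow (3.3) with $\beta=-\gamma$ we have, by (2.4),
$$\frac{dI}{dt}=\int e^{(n-4)w}\big(\sigma_2(A_w)-\psi^2\big)w_t=-\int e^{(n-4)w}\sigma_1(A_w)\,w_t^2\le0.$$
Lemma 3.2 therefore gives
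$$I(w)\ge I(\bar w)=\Big(\frac1{n-4}-\frac1a\Big)\mathcal F(\bar w).$$
Letting $\gamma\to0$ we obtain (3.10). $\square$

## 4. Proof of Lemma 2.1

For $0\le p\le4$ we consider the equation
$$\sigma_2(A_w)=\Lambda e^{pw},\tag{4.1}$$
which is (1.1) when $p=4$. Put $q=p+n-4$. When $q>0$, we say that $w$ is *normalized* if $\int e^{qw}=1$. A normalized solution of (4.1) satisfies $\mathcal F(w)=\Lambda$.

**4.1. Blow-up analysis.**

**Lemma 4.1.** *Let $w_i$ be admissible invariant solutions of (4.1), with constants $\Lambda_i$ and exponents $p_i\to p$. If $p=4$, assume also that the $w_i$ are normalized and that $\limsup\Lambda_i<Y^*$. Then a subsequence of $w_i-\max w_i$ converges in $C^\infty$ to an admissible function.*

*Proof.* Let $f_i=\Lambda_ie^{p_iw_i}$, and let $x_i$ be a maximum point of $w_i$. Then $f_i(x_i)\ge\min\sigma_2(A_0)>0$. Put $r_i=f_i(x_i)^{-1/4}$. By (3.5) with $h$ constant,
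$$|\nabla w_i|^2+|\nabla^2w_i|\le Cr_i^{-2}.\tag{4.2}$$
If $r_i$ is bounded away from zero, then $f_i$ lies between positive constants, and the conclusion follows from the Evans–Krylov estimates.

Suppose instead that $r_i\to0$ and $x_i\to x$ along a subsequence. In the chart at $x$, set
$$\tilde w_i(y)=w_i(\exp_{x_i}r_iy)-w_i(x_i).$$
These functions solve $\sigma_2(A_{\tilde w_i})=e^{p_i\tilde w_i}$ for background metrics converging to $g_E$. By (4.2) they are locally bounded in $C^2$. So a subsequence converges smoothly on compact sets to an entire admissible solution $\tilde w$. By the Liouville theorem, $p=4$ and $e^{2\tilde w}g_E$ is a round metric with $\sigma_2=1$. Its volume is
$$V=\omega\Big(\frac{n(n-1)}8\Big)^{n/4}.$$

Since $\Lambda_i$ is bounded, $w_i(x_i)>0$ for large $i$. Hence
$$e^{q_iw_i(x_i)}r_i^n=\Lambda_i^{-n/4}e^{(n-4)(1-p_i/4)w_i(x_i)}\ge\Lambda_i^{-n/4}.$$
For every neighbourhood $U$ of $x$ in $M$ it follows that
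$$\liminf\ \Lambda_i^{n/4}\int_Ue^{q_iw_i}\ge\frac V{|\Gamma_x|}.$$
By invariance the same holds at every point of the orbit $Gx$. Summing over disjoint neighbourhoods and using the normalization, we get
$$\liminf\Lambda_i^{n/4}\ge\theta V=(Y^*)^{n/4}.$$
This contradicts the hypothesis. $\square$

**4.2. The case $n\ge5$.**

**Lemma 4.2.** *Let $n\ge5$ and $0<p<4$. Let $w_0$ be smooth, invariant and normalized, with $R_{g_{w_0}}>0$. Then (4.1) has a normalized admissible invariant solution with $\Lambda\le\mathcal F(w_0)$.*

*Proof.* By Lemma 3.3 we can define normalized admissible invariant functions $w_1,w_2,\dots$ and constants $\Lambda_j>0$ by
$$\sigma_2(A_{w_{j+1}})=\Lambda_je^{pw_j},\qquad j\ge0.\tag{4.3}$$
We apply Hölder's inequality, and then (3.10) with $w=w_j$ and $\bar w=w_{j+1}$. This gives
$$\mathcal F(w_{j+1})=\Lambda_j\int e^{(n-4)w_{j+1}+pw_j}\le\Lambda_j\le\mathcal F(w_j).\tag{4.4}$$
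In particular $\Lambda_j\le\mathcal F(w_0)$.

Let $E_j=1+\max(|\nabla w_j|^2+|\nabla^2w_j|)$. On a ball of radius $E_j^{-1/2}$ we have $w_j\ge\max w_j-1$. The normalization therefore gives $e^{q\max w_j}\le CE_j^{n/2}$. So when (3.5) is applied to (4.3), we have
$$m\le CE_j^{s},\qquad b\le CE_j,\qquad\text{where }s=\frac{np}{4q}.$$
Here $s<1$, because $4q-np=(n-4)(4-p)>0$. Thus
$$E_{j+1}\le CE_j^{(1+s)/2},$$
and the sequence $E_j$ is bounded.

By the normalization and Lemma 3.3, the sequence $w_j$ is bounded in every $C^l$, and $\Lambda_j\ge c>0$. By (4.4), $\Lambda_j$ and $\mathcal F(w_j)$ decrease to a common limit $\Lambda>0$. Choose a subsequence along which $w_j\to w$ and $w_{j+1}\to w'$ smoothly. Then
$$\sigma_2(A_{w'})=\Lambda e^{pw},\qquad\int e^{(n-4)w'+pw}=1=\int e^{qw}=\int e^{qw'}.$$
The equality case of Hölder's inequality gives $w=w'$. $\square$

*Proof of Lemma 2.1 for $n\ge5$.* Let $w_0$ be a competitor in (2.1) with $\mathcal Y(w_0)<Y^*$. For each $p\in(0,4)$, normalize $w_0$ and apply Lemma 4.2. We obtain normalized solutions whose constants satisfy
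$$\limsup_{p\to4}\Lambda_p\le\mathcal Y(w_0).$$
By Lemma 4.1, a subsequence converges to an admissible invariant solution $w$ of (1.1), with unit volume and $\mathcal Y(w)\le\mathcal Y(w_0)$.

Now let $w_0$ run through a minimizing sequence, and apply Lemma 4.1 with $p_i=4$ to the resulting solutions. The limit is a solution attaining $Y$. $\square$

**4.3. The case $n=4$.** Here $\mathcal Y\equiv Y$, so it suffices to find an admissible invariant solution.

Let $X$ be the Banach space of invariant $C^2$ functions of mean zero. For $h\in X$, let $S(h)$ be the function given by Lemma 3.3. The map $S:X\to X$ is compact by the estimate in that lemma, and it is continuous by uniqueness.

The solutions of $w=S(pw)$, $0\le p\le4$, are smooth admissible solutions of (4.1). When $p>0$ they have $\Lambda=Y<Y^*$ after normalization. Hence by Lemma 4.1 they form a bounded subset of $X$.

For $p=0$ the map $w\mapsto S(pw)$ is constant. So the Leray–Schauder degree of $w-S(pw)$ on a large ball is $1$ for every $p\in[0,4]$. In particular there is a solution for $p=4$. This completes the proof of Lemma 2.1. $\square$

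## 5. Proof of Lemma 2.2

If $\theta=\infty$ there is nothing to prove. Otherwise fix a point $z$ at which $\theta$ is attained, and let $N=\#(Gz)$. Put
$$\mu^*=n(n-1)(\theta\omega)^{2/n},\qquad\text{so that}\quad Y^*=\frac{(\mu^*)^2}{8n(n-1)}.$$

**5.1. Test functions for the conformal Laplacian.** Brendle [Br] obtained sharp estimates of the following type by correcting the standard bubble with the help of the second variation of the Einstein–Hilbert functional. We need only a weak form, but it must be invariant, so we include a proof.

**Lemma 5.1.** *Fix a small $\delta>0$. For small $\varepsilon>0$ there are smooth invariant functions $v_\varepsilon\ge0$, supported in the $\delta$-neighbourhood of $Gz$, such that*
$$\int v_\varepsilon^{\frac{2n}{n-2}}=1,\qquad v_\varepsilon\le C\varepsilon^{-\frac{n-2}2},\qquad\int v_\varepsilon Lv_\varepsilon\le\mu^*+C\varepsilon^{n-3}.\tag{5.1}$$
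*The constant $C$ is independent of $\varepsilon$.*

*Proof. Step 1: a normal form.* Lift $g_0$ to normal coordinates on a small ball in the chart at $z$. Let $K\subset O(n)$ be the compact group of linear isometries of the lifted metric. It contains $\Gamma_z$ and the lifts of the elements of $G$ which fix $z$.

Consider the metrics obtained from $g_0$ near the origin by a $K$-invariant conformal factor and a $K$-equivariant change of coordinates fixing the origin. Let $d\le n$ be the largest integer such that one of them, say $g$, satisfies $g=g_E+O(|x|^d)$. Then $d\ge2$, and
$$g=g_E+P+O(|x|^{d+1}),$$
where $P$ is a $K$-invariant tensor whose entries are homogeneous polynomials of degree $d$.

We claim that if $d<n$, then
$$P-\mathcal L_Xg_E\ \text{ is not pure trace for any smooth vector field }X\text{ near }0.\tag{5.2}$$
Suppose such an $X$ exists. Replace it by the part of degree $d+1$ of its Taylor series, and average over $K$. Then $P=\mathcal L_Xg_E+\chi g_E$, with $X$ and $\chi$ homogeneous and $K$-invariant. Pulling $g$ back by $x\mapsto x-X(x)$ and multiplying by $e^{-\chi}$ removes $P$. This contradicts the choice of $d$.

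After a cut-off we may assume that $g=g_E+\tau$ is defined on all of $\mathbb R^n$, where $\tau$ is $K$-invariant and compactly supported, and $|\tau|\le\frac14$.

*Step 2: expansion on the sphere.* Let $\bar g=\Omega^2g_E$, with $\Omega=2/(1+|y|^2)$, be the round metric on $S^n$. The tensor
$$k_\varepsilon=\Omega^2\tau_{ij}(\varepsilon y)\,dy^idy^j$$
is smooth on $S^n$ and vanishes for $|y|\ge C/\varepsilon$. In this step all norms, derivatives and integrals refer to $\bar g$. We have
$$|k_\varepsilon|+|\nabla k_\varepsilon|\le C\varepsilon^d(1+|y|)^{d+1}.\tag{5.3}$$

Let $\mathcal E(g')=\operatorname{Vol}(g')^{(2-n)/n}\int R_{g'}\,dv_{g'}$. The round metric is a critical point of $\mathcal E$. After an integration by parts, the total scalar curvature of $\bar g+k$ takes the form $\int\big(a(k)+b(k)(\nabla k,\nabla k)\big)$, with smooth coefficients $a$ and $b$. Hence for $|k|\le\frac12$,
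$$\mathcal E(\bar g+k)=\mathcal E(\bar g)+\mathcal B(k)+O\Big(\|k\|_{W^{1,2}}^3+\int|k|\big(|k|^2+|\nabla k|^2\big)\Big),\tag{5.4}$$
where $\mathcal B$ is a continuous quadratic form on $W^{1,2}$. By diffeomorphism invariance, the tensors $\mathcal L_X\bar g$ lie in the null space of $\mathcal B$. On trace-free, divergence-free tensors we have [Be, Chapter 4]
$$\mathcal B(k)=-c_n\int\big(|\nabla k|^2+2|k|^2\big),\qquad c_n>0.\tag{5.5}$$

We claim that there is a smooth $K$-invariant function $\varphi$ on $S^n$ such that the metrics $\bar g_\varepsilon=(1+\varepsilon^d\varphi)(\bar g+k_\varepsilon)$ satisfy
$$\mathcal E(\bar g_\varepsilon)\le\mathcal E(\bar g)+C\varepsilon^{n-3}.\tag{5.6}$$

If $2d\ge n-3$, we take $\varphi=0$. Then (5.6) follows from (5.4), since by (5.3)
$$\|k_\varepsilon\|_{W^{1,2}}^2\le C\varepsilon^{2d}\int_0^{C/\varepsilon}(1+r)^{2d+1-n}\,dr\le C\varepsilon^{n-3}.$$

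If $2d\le n-4$, then $(1+|y|)^{d+1}\in L^2(S^n)$. By dominated convergence, $\varepsilon^{-d}k_\varepsilon\to k_0:=\Omega^2P$ in $W^{1,2}$. Solving the elliptic system for the conformal Killing operator gives the decomposition
$$k_0=k^{TT}+\mathcal L_X\bar g+\varphi_0\bar g.$$
Here $X\in W^{2,2}$, $\varphi_0\in W^{1,2}$, and $k^{TT}$ is trace-free and divergence-free. By averaging we may take all three terms to be $K$-invariant.

By elliptic regularity, $X$ is smooth on $\mathbb R^n$. So (5.2) shows that $k^{TT}\ne0$, and (5.5) gives $\mathcal B(k_0-\varphi_0\bar g)<0$. Choose a smooth $K$-invariant $\varphi$ so close to $-\varphi_0$ in $W^{1,2}$ that $\mathcal B(k_0+\varphi\bar g)<0$.

For $k=\bar g_\varepsilon-\bar g$ we have $\varepsilon^{-d}k\to k_0+\varphi\bar g$ in $W^{1,2}$. Also $|k|\le\frac12$ and $k\to0$ almost everywhere. So by (5.3) and dominated convergence, the remainder in (5.4) is $o(\varepsilon^{2d})$. Hence $\mathcal E(\bar g_\varepsilon)<\mathcal E(\bar g)$ for small $\varepsilon$, and (5.6) holds in this case too.

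*Step 3: transfer to $M$.* In the variable $x=\varepsilon y$ we have $\bar g_\varepsilon=U^{4/(n-2)}g$, where
$$U=\Big(\frac{2\varepsilon}{\varepsilon^2+|x|^2}\Big)^{\frac{n-2}2}\big(1+\varepsilon^d\varphi(x/\varepsilon)\big)^{\frac{n-2}4}.$$
Thus $\mathcal E(\bar g_\varepsilon)$ is the Yamabe quotient of $U$ on $(\mathbb R^n,g)$. Moreover
$$U\le C\varepsilon^{-\frac{n-2}2},\qquad U+|x||\nabla U|\le C\varepsilon^{\frac{n-2}2}|x|^{2-n}.$$
So multiplying $U$ by a fixed radial cut-off function, with small support, changes the quotient by $O(\varepsilon^{n-2})$.

Now undo the conformal and coordinate changes of Step 1. The resulting function is $K$-invariant. It therefore descends to $M$, and extends to an invariant function supported near $Gz$. This multiplies both integrals in the Yamabe quotient by $N/|\Gamma_z|=\theta$, and so multiplies the quotient by $\theta^{2/n}$. Since $\theta^{2/n}\mathcal E(\bar g)=\mu^*$, we obtain (5.1) after normalizing. $\square$

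**5.2. The strict inequality.** Assume that no fixed point of $G$ has a Ricci-flat Green metric. On $M\setminus Gz$ put
$$\mathcal G=\frac1N\sum_{z'\in Gz}\mathcal G_{z'},\qquad\hat g=\mathcal G^{4/(n-2)}g_0.$$

We first check that $\hat g$ is not Ricci-flat. For $N=1$ this is our assumption. For $N\ge2$, the function $\mathcal G_z/\mathcal G$ is nonconstant and $\hat g$-harmonic. By (2.5), the $\hat g$-length of its gradient tends to zero at each pole. If $\hat g$ were Ricci-flat, Bochner's formula and the maximum principle would force this gradient to vanish, a contradiction.

Since $\hat g$ is scalar-flat, there is therefore a closed ball $B\subset M\setminus Gz$ on which $\mathring A_{\hat g}\ne0$. By continuity there are $\eta,c_0>0$ such that
$$\int_B|\mathring A_g|_g^2\,dv_g\ge c_0\quad\text{whenever }g=u^{\frac4{n-2}}g_0\ \text{ and }\ \|u-\mathcal G\|_{C^2(B)}\le\eta.\tag{5.7}$$
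Fix $\delta$ so small that the $\delta$-balls about the points of $Gz$ are disjoint from each other and from $B$, and
$$\|\mathcal G_y-\mathcal G_{z'}\|_{C^2(B)}\le\eta\quad\text{whenever }z'\in Gz\ \text{ and }\ \operatorname{dist}(y,z')\le\delta.\tag{5.8}$$
From now on, constants are independent of $\varepsilon$.

Let $v=v_\varepsilon$ be given by Lemma 5.1. Let $\mu>0$ be the first eigenvalue, and $\phi>0$ the first eigenfunction, of
$$L\phi=\mu\,v^{\frac4{n-2}}\phi,\qquad\int\phi^{\frac{2n}{n-2}}=1.\tag{5.9}$$
The function $\phi$ is of class $C^{2,\alpha}$. It is invariant because the first eigenvalue is simple. Using $v$ as a test function in the Rayleigh quotient, we get
$$\mu\le\mu^*+C\varepsilon^{n-3}.\tag{5.10}$$

The metric $g=\phi^{4/(n-2)}g_0$ has unit volume and scalar curvature
$$R_g=\mu(v/\phi)^{4/(n-2)}\ge0.$$
Thus $\int R_g^{n/2}dv_g=\mu^{n/2}$. Since $n\ge4$, Hölder's inequality gives
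$$\int R_g^2\,dv_g\le\mu^2.\tag{5.11}$$

Next we estimate the trace-free term in (1.3). Put $\kappa=\int L\phi>0$. By (5.1) and (5.9), $-\Delta\phi\le C\varepsilon^{-2}\phi$. The local maximum estimate on balls of radius $\varepsilon$ gives $\sup\phi\le C\varepsilon^{-(n-2)/2}$. By the Sobolev inequality, $c\le\int\phi L\phi\le\kappa\sup\phi$. Hence
$$\kappa\ge c\,\varepsilon^{(n-2)/2}.\tag{5.12}$$

The function $L\phi$ is nonnegative and invariant, and it is supported in the $N$ balls of radius $\delta$. So its integral over each ball is $\kappa/N$. The Green representation formula and (5.8) give
$$\|\phi/\kappa-\mathcal G\|_{C^2(B)}\le\eta.$$
By (5.7), scaling and (5.12),
$$\int_B|\mathring A_g|_g^2\,dv_g\ge c_0\,\kappa^{\frac{2(n-4)}{n-2}}\ge c\,\varepsilon^{n-4}.\tag{5.13}$$

Combining (1.3), (5.10), (5.11) and (5.13), we obtain for small $\varepsilon$
$$\int\sigma_2(g)\,dv_g\le Y^*+C\varepsilon^{n-3}-\tfrac c2\,\varepsilon^{n-4}<Y^*.$$
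Finally, $L(\phi+t)>0$ for $t>0$. So $g$ is a $C^2$ limit of smooth invariant conformal metrics of positive scalar curvature. It follows that $Y<Y^*$. $\square$

## 6. Proofs of Lemma 2.3 and Theorem 2.1

**6.1. Proof of Lemma 2.3.** Let $g=g_w$ solve (1.1). At a maximum point of $w$ we have $A_w\ge A_0$. So the constant in (1.1) is positive, and $g$ is admissible because $M$ is connected.

Scale $g$ so that $\sigma_2(g)=n(n-1)/8$. Write $A=A_g$ and $J=\sigma_1(g)$. By (1.3),
$$J\ge\tfrac n2,\quad\text{with equality exactly where }A=\tfrac12g.\tag{6.1}$$

We now compute with respect to $g$. Write $\hat g:=\hat g_z=u^{-2}g$, and put $\Pi=|\nabla u|^2/u$. By (2.5), near $z$ the function $u$ is comparable to $r^2$ and $|\nabla u|\le Cr$. Since $A_{\hat g}=0$,
$$\nabla^2u=-uA+\tfrac12\Pi\,g.$$
Contracting with $g$, and with the divergence-free tensor $Jg-A$, we get
$$\Delta u=-Ju+\frac n2\Pi,\qquad\operatorname{div}\big((Jg-A)\nabla u\big)=\frac{n-1}2\Big(J\Pi-\frac n2u\Big).$$
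Both left hand sides have integral zero over $M\setminus\{z\}$, because the boundary terms at $z$ vanish. Therefore
$$\int(u+\Pi)\Big(J-\frac n2\Big)\,dv_g=0.$$
By (6.1) it follows that $A=\frac12g$ everywhere.

Let $\zeta=1/u$, so that $g=\zeta^{-2}\hat g$. Since $A_{\hat g}=0$, the relation $A=\frac12g$ reads
$$\hat\nabla^2\zeta=\lambda\hat g,\qquad\lambda=\frac{1+|\hat\nabla\zeta|_{\hat g}^2}{2\zeta}>0.$$
Taking the divergence and using $Ric_{\hat g}=0$, we see that $\lambda$ is constant. Hence $\hat\nabla\zeta$ is a homothetic vector field. The function $F=|Rm_{\hat g}|_{\hat g}^2$ therefore satisfies
$$dF(\hat\nabla\zeta)=-4\lambda F.$$

The curvature tensor of $\hat g$ equals its Weyl tensor, so $F=u^4|W_g|_g^2$ tends to zero at $z$. At a positive maximum of $F$, the last identity would give $F=0$. Thus $F\equiv0$, and $\hat g$ is flat. $\square$

**6.2. Proof of Theorem 2.1.** Clearly (b) implies (a). By Lemma 2.3, (a) implies (c).

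Assume (c). If no fixed point of $G$ has a Ricci-flat Green metric, then (b) follows from Lemmas 2.1 and 2.2. Otherwise there is a fixed point $z$ such that $\hat g_z$ is flat.

A complete flat orbifold is the quotient of $\mathbb R^n$ by a discrete group of isometries [R, Chapter 13]. By (2.5), $\hat g_z$ has Euclidean volume growth, so this group is finite. The lifts of the elements of $G$ then form a group of isometries of $\mathbb R^n$ with bounded orbits. It has a fixed point, which we take as the origin of coordinates $y$.

The metric
$$g=\frac4{(1+|y|^2)^2}\,\hat g_z=v^{4/(n-2)}g_0$$
is invariant and has constant curvature $1$ on $M\setminus\{z\}$. By (2.5), $|y|$ is comparable to $1/r$ near $z$. So $v$ lies between positive constants there. Since $Lv=n(n-1)v^{(n+2)/(n-2)}$, the singularity at $z$ is removable. Thus $g$ is smooth on $M$, and (b) holds. $\square$

**6.3. Proof of Corollary 2.1.** For each element $\gamma$ of the group write $\gamma^*g_0=u_\gamma^{-2}g_0$. Let $u$ be the average of $u_\gamma$ with respect to Haar measure. The metric $u^{-2}g_0$ is invariant. Its Schouten tensor $A$ satisfies
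$$uA=\nabla^2u-\frac{|\nabla u|^2}{2u}g_0+uA_0.$$
Since $|\nabla u|^2/u$ is convex in $(u,\nabla u)$, this metric is admissible. So we may assume (H1) and (H2).

On a manifold, (2.5) shows that every Green metric has asymptotic volume ratio $1$. If it is Ricci-flat, then it is flat by the Bishop–Gromov theorem. Hence (c) holds, and Theorem 2.1 applies. $\square$

## 7. Some remarks

**7.1. Two examples.** Let $\eta_1,\eta_2,\eta_3$ be the standard left-invariant orthonormal coframe of the unit sphere $S^3$. LeBrun's scalar-flat ALE metric on the line bundle $\mathcal O(-m)$ over $\mathbb{CP}^1$ is [Le]
$$\hat g=\Phi^{-1}dr^2+r^2\big(\eta_1^2+\eta_2^2+\Phi\,\eta_3^2\big),\qquad\Phi=(1-s)\big(1+(m-1)s\big),\quad s=r^{-2}\le1.$$
The metric $g_0=(1+r^2)^{-2}\hat g$ extends smoothly to the one-point compactification. The added point $z$ has group $\mathbb Z_m$, and $\hat g$ is a constant multiple of $\hat g_z$.

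The Schouten tensor of $\hat g$ has the double eigenvalues $\pm(m-2)s^2$. A computation then shows that $A_{g_0}$ has the double eigenvalues $(1+s)(\alpha\pm\beta)$, where
$$\alpha=2-m+2(m-1)s+\frac{2\Phi}{1+s},\qquad\beta=(3m-4)s.$$
Thus $\sigma_2(g_0)=2(1+s)^2(3\alpha^2-\beta^2)$. For $m=2$ and $m=3$ we have
$$\alpha\ge ms+(4-m)(1-s),\qquad3m^2>(3m-4)^2.$$
So $g_0$ is admissible in both cases.

For $m=2$, $\hat g$ is the Eguchi–Hanson metric, which is Ricci-flat and not flat. By Theorem 2.1, equation (1.1) has no solution in this admissible class.

For $m=3$, $\hat g$ has negative mass and is not Ricci-flat. The only point fixed by $U(2)$ is $z$. By Lemmas 2.1 and 2.2, there is a $U(2)$-invariant conformal metric with constant $\sigma_2$. In contrast, the class contains no $U(2)$-invariant metric of constant scalar curvature [V2, Theorem 1.4]. So the invariant σ₂ problem can be solvable when the invariant Yamabe problem is not.

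**7.2. Other curvatures and dimensions.** The restriction to $\sigma_2$ enters through the variational formula (2.4) and the identity (1.3). The assumption $n\ge4$ is used in the volume estimate of Lemma 4.1 and in (5.11). We make no claim for $\sigma_k$ with $k\ge3$, or for three-dimensional orbifolds.

## References

[AB] K. Akutagawa and B. Botvinnik, The Yamabe invariants of orbifolds and cylindrical manifolds, and $L^2$-harmonic spinors, J. Reine Angew. Math. 574 (2004), 121–146.

[Ak] K. Akutagawa, Computations of the orbifold Yamabe invariant, Math. Z. 271 (2012), 611–625.

[Au] T. Aubin, Équations différentielles non linéaires et problème de Yamabe concernant la courbure scalaire, J. Math. Pures Appl. 55 (1976), 269–296.

[Be] A. L. Besse, Einstein manifolds, Springer, 1987.

[Br] S. Brendle, Convergence of the Yamabe flow in dimension 6 and higher, Invent. Math. 170 (2007), 541–576.

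[CGY] S.-Y. A. Chang, M. Gursky and P. Yang, An a priori estimate for a fully nonlinear equation on four-manifolds, J. Anal. Math. 87 (2002), 151–186.

[Ch] S.-Y. S. Chen, Local estimates for some fully nonlinear elliptic equations, Int. Math. Res. Not. (2005), 3403–3425.

[FW] H. Fang and W. Wei, σ₂ Yamabe problem on conic 4-spheres, arXiv:1810.05073.

[GeW] Y. Ge and G. Wang, On a fully nonlinear Yamabe problem, Ann. Sci. École Norm. Sup. 39 (2006), 569–598.

[GLW] Y. Ge, C.-S. Lin and G. Wang, On the σ₂-scalar curvature, J. Differential Geom. 84 (2010), 45–86.

[GT] D. Gilbarg and N. S. Trudinger, Elliptic partial differential equations of second order, 2nd ed., Springer, 1983.

[Gu] M. Gursky, The principal eigenvalue of a conformally invariant differential operator, with an application to semilinear elliptic PDE, Comm. Math. Phys. 207 (1999), 131–143.

[GuW] P. Guan and G. Wang, A fully nonlinear conformal flow on locally conformally flat manifolds, J. Reine Angew. Math. 557 (2003), 219–238.

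[GV] M. Gursky and J. Viaclovsky, Prescribing symmetric functions of the eigenvalues of the Ricci tensor, Ann. of Math. 166 (2007), 475–531.

[GWW] Y. Ge, G. Wang and W. Wei, The $\sigma_k$-Yamabe problem revisited, arXiv:2605.05414.

[HV] E. Hebey and M. Vaugon, Le problème de Yamabe équivariant, Bull. Sci. Math. 117 (1993), 241–286.

[HY] F. Hang and P. Yang, Sign of Green's function of Paneitz operators and the Q curvature, Int. Math. Res. Not. (2015), 9775–9791.

[JV] T. Ju and J. Viaclovsky, Conformally prescribed scalar curvature on orbifolds, arXiv:2112.05207.

[K] N. V. Krylov, Nonlinear elliptic and parabolic equations of the second order, Reidel, 1987.

[Le] C. LeBrun, Counter-examples to the generalized positive action conjecture, Comm. Math. Phys. 118 (1988), 591–596.

[LL] A. Li and Y. Y. Li, On some conformally invariant fully nonlinear equations, II. Liouville, Harnack and Yamabe, Acta Math. 195 (2005), 117–154.

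[O] M. Obata, The conjectures on conformal transformations of Riemannian manifolds, J. Differential Geom. 6 (1971), 247–258.

[R] J. G. Ratcliffe, Foundations of hyperbolic manifolds, 2nd ed., Springer, 2006.

[S] R. Schoen, Conformal deformation of a Riemannian metric to constant scalar curvature, J. Differential Geom. 20 (1984), 479–495.

[STW] W. Sheng, N. S. Trudinger and X.-J. Wang, The Yamabe problem for higher order curvatures, J. Differential Geom. 77 (2007), 515–553.

[V1] J. Viaclovsky, Conformal geometry, contact geometry, and the calculus of variations, Duke Math. J. 101 (2000), 283–316.

[V2] J. Viaclovsky, Monopole metrics and the orbifold Yamabe problem, Ann. Inst. Fourier 60 (2010), 2503–2543.

[V3] J. Viaclovsky, Einstein metrics and Yamabe invariants of weighted projective spaces, Tohoku Math. J. 65 (2013), 297–311.

[W] W. Wu, Rigidity, sharp inequalities, and stability for σ₂-curvature by a reference curvature technique, arXiv:2609.10523.
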